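\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assG}{Assumption (G)}
\newtheorem*{assF}{Assumption (F)}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Fisher--KPP fronts in cones]{Fisher--KPP fronts in cones with a rough absorbing boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Fisher--KPP equation with the Dirichlet condition in a domain that differs from a Lipschitz cone only within bounded distance of the boundary of the cone. We determine the position of the front up to $o(1)$, uniformly in all directions, including those along the boundary. Far from the boundary the profile is the one-dimensional wave. Near the boundary it is an entire solution, which we characterise by its tail. In particular, we prove convergence to a travelling wave along an edge of the cone and to a pulsating wave along a periodic wall.
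\end{abstract}

\maketitle

\section{Introduction, assumptions and main results}

\subsection{Introduction}
Fix $d\ge2$ and a domain $\Sigma$ in the unit sphere of $\R^d$. Put $K=\{r\theta: r>0,\ \theta\in\Sigma\}$, with $K=\R^d$ if $\Sigma$ is the whole sphere. In a domain $\Omega\subset K$ consider the problem
\begin{equation}\label{kpp}
\partial_tu=\Delta u+f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ outside }\Omega .
\end{equation}
The model case is $f(u)=u-u^2$. The initial function $u_0\not\equiv0$ is continuous, takes values in $[0,1]$ and has compact support in $\Omega$. We want to know where the front of $u$ lies at a large time $t$, and what shape it has.

On the line the solution approaches the wave of minimal speed $2$, placed at $2t-\frac32\log t+\mathrm{const}$. This is due to Kolmogorov, Petrovskii and Piskunov \cite{KPP}, Uchiyama \cite{U} and Bramson \cite{Br}; see \cite{HNRR,NRR} for analytic proofs. In $\R^d$, G\"artner \cite{Ga} located the front at $|x|=2t-\frac{d+2}2\log t+O(1)$, and Ducrot \cite{Du} identified its profile. Roquejoffre, Rossi and Roussier-Michon \cite{RRR} proved that the bounded term converges to a function of the direction.

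Less is known when the boundary is absorbing and unbounded. Lou and Lu \cite{LL} found the spreading speed in a cone. H.~Berestycki and Graham \cite{BG} found the speed in a half-space and constructed waves moving along the wall. J.~Berestycki, Graham, Kim and Mallein \cite{BGKM} proved that the slowest of these waves is unique up to isometries, and described its tail. They single out convergence of solutions to such waves as the other major question, and announce further work on the half-space. For cones, the published results known to us give only the speed.

In this paper we settle the convergence problem for all Lipschitz cones. The cone need not be convex, and its wall may be replaced by a rough one within bounded distance. Two difficulties arise. The logarithmic delay depends on the distance to the boundary and on the local geometry there. Also, there is in general no single limiting wave with which $u$ could be compared.

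We follow \cite{Ga,HNRR} in treating the nonlinearity as absorption on a moving boundary. Our main tool is the classical time inversion $(t,x)\mapsto(1/t,x/t)$. It preserves the cone and turns the moving sphere $|x|=2t$ into a fixed one. The shift of the front then becomes a boundary derivative of a solution of the heat equation, and the boundary Harnack principle controls it in all directions at once. We estimate the errors by optional stopping for the squared radius and by summing power bounds near the boundary over dyadic scales. These two devices are used for Markov chains in cones by Denisov and Zhang \cite{DZ}.

\subsection{Assumptions and main results}
Write $\theta(x)=x/|x|$, and let $\delta(x)$ be the distance from $x$ to $\R^d\setminus K$. Thus $\delta\equiv\infty$ if $K=\R^d$.

\begin{assG}
The set $\Sigma$ is a Lipschitz domain or the whole sphere. For some $L>0$,
\[
\{x\in K:\ |x|>L,\ \delta(x)>L\}\subset\Omega\subset K .
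\]
For some $c>0$, the set $B(x,r)\setminus\Omega$ has volume at least $cr^d$ whenever $x\in\partial\Omega$ and $r\le1$.
\end{assG}

\begin{remark}
The volume condition makes $u$ uniformly H\"older continuous on $[1,\infty)\times\R^d$; see \cite{LSU}. We require no other regularity of $\partial\Omega$. Taking $K=\R^d$, we cover the exterior of a bounded obstacle.
\end{remark}

\begin{assF}
We have $f\in C^1[0,1]$ and $f(s)=s(1-q(s))$. The function $q$ is non-decreasing, $q<1$ on $[0,1)$, $q(1)=1$, and $0\le q(s)\le Cs^\gamma$ for some $\gamma>0$.
\end{assF}

Under (F) the equation $W''+2W'+f(W)=0$ has a decreasing solution with
\[
W(-\infty)=1,\qquad W(z)\sim ze^{-z},\quad z\to+\infty ;
\]
see \cite{AW,U}. Let $m>0$ be the principal Dirichlet eigenfunction of $\Sigma$. Let $p\ge0$ be such that $p(p+d-2)$ is its eigenvalue. Then
\[
h(x)=|x|^pm(\theta(x))
\]
is harmonic in $K$ and vanishes on $\partial K$. We put $h=0$ outside $K$. If $K=\R^d$, then $p=0$ and $h\equiv1$. Both assumptions are in force throughout the paper.

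Our first result describes the solution away from the boundary.

\begin{theorem}\label{thm1}
There is a continuous function $A:\overline\Sigma\to(0,\infty)$ such that, with $\theta=\theta(x)$,
\[
u(t,x)-W\Big(|x|-2t+\frac{d+2}2\log t-\log\big(A(\theta)m(\theta)\big)\Big)\to0
\]
uniformly as $\min(t,|x|,\delta(x))\to\infty$.
\end{theorem}

No rate is imposed on $\delta(x)$. Hence $\theta$ may approach $\partial\Sigma$, and $\log m(\theta)$ may be of order $\log t$.

To reach the boundary itself, put $h_r(x)=\sup_{|y-x|\le r}h(y)$ and define
\begin{equation}\label{chi}
\chi(t,x)=|x|-2t+\frac{d+2}2\log t-\log\frac{A(\theta(x))h_1(x)}{|x|^p},
\end{equation}
where $t\ge1$, $x\in\overline K$ and $|x|\ge1$. Call a sequence $x_j\in\overline K$ with $|x_j|\to\infty$ \emph{regular} if the following limits exist:
\begin{enumerate}
\item[(a)] $\theta(x_j)\to e$;
\item[(b)] $h(x_j+\cdot)/h_1(x_j)\to g$ locally uniformly;
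\item[(c)] $\operatorname{dist}(x_j+\cdot,\R^d\setminus\Omega)$ converges locally uniformly, possibly to $+\infty$.
\end{enumerate}
Let $\Omega_\infty$ be the set where the limit in (c) is positive. Let $K_\infty=\{g>0\}$, let $\delta_\infty$ be the distance to its complement, and put $g_1(x)=\sup_{|y-x|\le1}g(y)$. We show in Section~\ref{sec:thm2} that every sequence in $\overline K$ tending to infinity has a regular subsequence.

\begin{theorem}\label{thm2}
Let $(x_j)$ be regular. For $t\in\R$ and $x\in K_\infty$ put $z=x\cdot e-2t$ and $\omega=z-\log g_1(x)$.
\begin{enumerate}
\item[(i)] Problem \eqref{kpp} in $\Omega_\infty$ has exactly one continuous solution $U:\R\times\R^d\to[0,1]$ such that, for some $C$,
\begin{align}
U(t,x)&\le Cg(x)(1+\omega^+)e^{-z},\label{tailA}\\
U(t,x)&\sim g(x)\,\omega\,e^{-z}\quad\text{uniformly as }\min(\omega,\delta_\infty(x))\to\infty .\label{tailB}
\end{align}
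\item[(ii)] If $\chi(t_j,x_j)\to s\in\R$, then, locally uniformly in $(t,x)$,
\[
u(t_j+t,x_j+x)\to U(t-s/2,x).
\]
\item[(iii)] If $\Omega_\infty+\lambda e=\Omega_\infty$, then $U(t+\lambda/2,x+\lambda e)=U(t,x)$.
\end{enumerate}
\end{theorem}

Thus the initial function affects the limiting front only through $A$. We give two applications.

\begin{corollary}\label{cor1}
Let $\Omega=K$ and $e\in\partial\Sigma$. Suppose that near $e$ the cone coincides with $\R e+D$, where $D\subset e^\perp$ is a Lipschitz cone whose positive harmonic function has degree $p_D$. Then there are a travelling wave $\Phi_D(x\cdot e-2t,y)$ in $\R e+D$, depending only on $D$ and $f$, and a constant $c$ such that
\[
u\Big(t,\Big(2t-\Big(\frac{d+2}2+p_D\Big)\log t+z\Big)e+y\Big)\to\Phi_D(z+c,y),\quad t\to\infty,
\]
locally uniformly in $z\in\R$ and $y\in e^\perp$.
\end{corollary}

Along an edge with dihedral angle $\vartheta\in(0,2\pi)$, the coefficient of $\log t$ is therefore $\frac{d+2}2+\frac\pi\vartheta$. Along an axis of the positive orthant it is $\frac{3d}2$. On a flat face, for $f(u)=u-u^2$, the limit is the wave of \cite{BGKM}, by the uniqueness theorem proved there.

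\begin{corollary}\label{cor2}
Let $\Omega=\{x_d>w(x_1,\dots,x_{d-1})\}$, where $w\ge0$ is bounded, Lipschitz and $\lambda$-periodic in $x_1$. Put $\mu(t)=2t-\frac{d+4}2\log t$. Then there are a constant $c$ and a pulsating wave $U$, with $U(t+\lambda/2,x+\lambda e_1)=U(t,x)$, such that for every $R$
\[
\sup_{|x-\mu(t)e_1|\le R}\big|u(t,x)-U(\mu(t)/2+c,x)\big|\to0,\quad t\to\infty .
\]
\end{corollary}

Section~\ref{sec:prelim} contains the time inversion and the estimates for Brownian motion in the cone. In Section~\ref{sec:shift} we construct the function $A$. In Section~\ref{sec:tail} we find the asymptotics of $u$ ahead of the front, down to large bounded distances from it. The main results are proved in Sections~\ref{sec:thm2} and~\ref{sec:thm1}. A martingale inequality used throughout is proved in Section~\ref{sec:ineq}.

\section{Preliminary estimates}\label{sec:prelim}

Constants $C,c$ may depend on $K,\Omega,f,u_0$ and may change from line to line.

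\subsection{Estimates for the harmonic function}
Brownian motion will have generator $\Delta$. Let $X$ be its Doob transform by $h$, that is, the diffusion with generator $\Delta+2\nabla\log h\cdot\nabla$. It never leaves $K$, and $1/h(X)$ is a supermartingale. Put
\[
n=d+2p,\qquad K'=\{x\in K:|x|>2\},\qquad H(x)=h(x)\int_2^{|x|}(2/r)^{n-1}\,dr .
\]
The function $H$ is positive and harmonic in $K'$, and vanishes on $\partial K'$.

Both $K$ and $K'$ are unbounded uniform domains. We quote the following facts about such domains. Parts (a) and (b) come from the Harnack inequality, the Carleson estimate and H\"older decay at the boundary \cite{JK,GS}. Parts (c)--(e) come from the Gaussian bounds and the parabolic Harnack inequality, valid up to the boundary, which Gyrya and Saloff-Coste \cite{GS} prove for the Doob transform.

\begin{lemma}\label{lem:h}
There are $\nu>0$ and $\alpha\in(0,1]$ such that the following hold for all $r,R,s>0$.
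\begin{enumerate}
\item[(a)] For $x,y\in\overline K$, $\ h_R(y)\le C\big(1+(R+|x-y|)/r\big)^\nu h_r(x)$.
\item[(b)] For $x\in K$, $\ c\min(1,\delta(x)/r)^\nu\le h(x)/h_r(x)\le C(\delta(x)/r)^\alpha$.
\item[(c)] Brownian motion started at $x\in K$ stays in $K$ up to time $r^2$ with probability at most $Ch(x)/h_r(x)$.
\item[(d)] For $x\in K$, $\ \pr_x(\sup_{v\le s}|X_v-x|>r)\le Ce^{-cr^2/s}$.
\item[(e)] Let $I$ be an open interval and $O\subset\R^d$ an open set. If a bounded solution $w$ of the heat equation in $I\times(K'\cap O)$ vanishes continuously on $I\times(\partial K'\cap O)$, then $w/H$ extends continuously to $I\times(\overline{K'}\cap O)$.
\end{enumerate}
\end{lemma}

Put $\eta=\alpha/4$. The next lemma shows that $X$ rarely comes close to $\partial K$.

\begin{lemma}\label{lem:near}
For $x\in K$ and $s,\eps>0$,
\[
\pr_x\big(\delta(X_v)\le\eps\sqrt s\ \text{ for some }v\in[s,4s]\big)\le C\eps^{2\eta}.
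\]
If $\delta(x)\ge\sqrt s$, the same bound holds with $[0,4s]$ in place of $[s,4s]$.
\end{lemma}

\begin{proof}
We may assume that $\eps<1$. Put $R=\eps^{-\alpha/(2\nu)}$. By Lemma~\ref{lem:h}(d), the process leaves $B(x,R\sqrt s)$ before time $4s$ with probability at most $C\eps^{\alpha/2}$. At points of this ball where $\delta\le\eps\sqrt s$, parts (a) and (b) give
\[
h\le C\eps^\alpha R^\nu h_{\sqrt s}(x)=C\eps^{\alpha/2}h_{\sqrt s}(x).
\]
By (c), $\E_x[1/h(X_s)]\le C/h_{\sqrt s}(x)$. The maximal inequality for the supermartingale $(1/h(X_v))_{v\ge s}$ now gives the first claim. If $\delta(x)\ge\sqrt s$, then $1/h(x)\le C/h_{\sqrt s}(x)$ by (b), and we apply the maximal inequality from time $0$.
\end{proof}

\subsection{Time inversion}
The function
\[
k(t,x)=t^{-d/2}e^{t-|x|^2/(4t)}h(x/t)
\]
solves $\partial_tk=\Delta k+k$ in $K$. Put
\[
\tau=1/t,\qquad \xi=x/t,\qquad N(\tau,\xi)=u(t,x)/k(t,x).
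\]
A direct calculation shows that
\begin{equation}\label{eqN}
\partial_\tau N+\Delta N+2\nabla\log h\cdot\nabla N=\tau^{-2}q(u)N,\qquad\xi\in\tau\Omega .
\end{equation}
The function $N$ is continuous for $\tau>0$, $\xi\in K$, and vanishes when $\xi\notin\tau\Omega$. We work in the shell $\cS=\{\xi\in K:1\le|\xi|\le4\}$, with $\tau\le1$. Define
\begin{equation}\label{phi}
\rho(\xi)=\frac{|\xi|^2}4-1,\qquad
\psi(\tau,\xi)=\frac{d+2}2\log\frac1\tau-\log h_\tau(\xi),\qquad
\varphi=\frac\rho\tau+\psi .
\end{equation}
Since $h_\tau(\xi)=t^{-p}h_1(x)$, we have
\begin{equation}\label{uN}
u(t,x)=\frac{h(x)}{h_1(x)}\,\frac{N(\tau,\xi)}\tau\,e^{-\varphi(\tau,\xi)} .
\end{equation}
By Lemma~\ref{lem:h}(a),
\begin{equation}\label{psi}
|\psi(\tau,\xi)|\le C\log(2/\tau),\qquad\xi\in\cS .
\end{equation}

We need two elementary bounds on $N$. First, $u_0\le Ck(1,\cdot)$, so $u(t,x)\le Ck(t+1,x)$ by comparison. The right-hand side is at most $Ck(t,x)$ for $|x|\le4t$. Second, $u\le1$, $f(u)\le u$ and Lemma~\ref{lem:h}(c) give $u\le Ch/h_1$ for $t\ge1$. Hence
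\begin{equation}\label{crude}
N\le C\qquad\text{and}\qquad N\le C\tau e^{\varphi},\qquad \tau\le1,\ \xi\in\cS .
\end{equation}

Put $b(\tau)=\tau^{3/4}$. By \eqref{uN}--\eqref{crude} and (F), there is $\sigma_0>0$ such that for $\tau\le\sigma_0$ and $\xi\in\cS$
\begin{equation}\label{sides}
N\le C\tau\ \text{ if }\rho(\xi)\le-b(\tau),\qquad
\tau^{-2}q(u)\le1\ \text{ if }\rho(\xi)\ge b(\tau).
\end{equation}
We decrease $\sigma_0$ so that $72\sigma_0^{1/4}\le1$, $L\sigma_0<1$ and $nv\le b(v)$ for $v\le\sigma_0$.

From now on $X$ starts from $\xi\in\cS$ at time $\tau$. A stopping time $T$ is \emph{admissible} if $\tau\le T\le\sigma_0$ and $X$ stays in $\cS$ up to time $T$. For $L'\ge2L$ put
\[
\zeta=\inf\{v\ge\tau:\ \delta(X_v)\le L'v\}.
\]
By (G), $X_v\in v\Omega$ as long as $v\le T$ and $v<\zeta$. We apply It\^o's formula to \eqref{eqN}, stopping when $X_v$ leaves $v\Omega$. For admissible $T$ this gives
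\begin{equation}\label{FK}
\E\big[N(T,X_T)e^{-J};\,T<\zeta\big]\le N(\tau,\xi)\le\E N(T,X_T),
\end{equation}
where
\[
J=\int_\tau^Tv^{-2}q\big(u(1/v,X_v/v)\big)\,dv .
\]

\subsection{Estimates for the radial martingale}
Since $x\cdot\nabla h=ph$, the process
\[
Z_v=\rho(X_v)-nv/2
\]
is a martingale. Its quadratic variation grows at rate $|X_v|^2/2$, which lies in $[1/2,8]$ while $X_v\in\cS$. Let $y\in\R$ and $Y=y+Z-Z_\tau$. By Lemma~\ref{lem:weak} below, every admissible $T$ satisfies
\begin{equation}\label{weak}
\sqrt s\,\pr(T\ge\tau+s)\le3\,\E|Y_T|,\qquad s>0 .
\end{equation}

The next lemma is the only tool needed to deal with the rough wall.

\begin{lemma}\label{lem:layer}
Let $y>0$, and let $T\le\sigma$ be admissible with $\E|Y_T|\le C_0y$. Then
\[
\E[|Y_\zeta|;\zeta\le T]\le Cy\left(\Big(\frac\tau{\min(\delta(\xi),y)}\Big)^\eta+\sigma^{\eta/2}\right),
\]
where $C$ depends also on $C_0$ and $L'$.
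\end{lemma}

\begin{proof}
Put $s_0=\min(\delta(\xi)^2,y^2,\sigma)$ and $s_i=2^is_0$. Consider those $i\ge0$ with $s_i\le\sigma$. The intervals
\[
I_0=[\tau,\tau+2s_0],\qquad I_i=[\tau+s_i,\tau+2s_i],\quad i\ge1,
\]
cover $[\tau,\sigma]$. For $v\in I_i$ we have $L'v\le\eps_i\sqrt{s_i}$, where $\eps_i=L'(\tau/\sqrt{s_i}+2\sqrt{s_i})$.

Put $v_0=\tau$ and $v_i=\tau+s_i/2$ for $i\ge1$. By Lemma~\ref{lem:near}, the conditional probability of $\{\zeta\in I_i\}$ given the past at time $v_i$ is at most $C\eps_i^{2\eta}$. The conditional Cauchy--Schwarz inequality and Doob's $L^2$ inequality give
\[
\E[|Y_\zeta|;\zeta\in I_i,\ \zeta\le T]\le C\eps_i^\eta\,\E\big[|Y_{v_i}|+\sqrt{s_i};\,T\ge v_i\big].
\]
The last expectation is at most $Cy$. For $i=0$ this holds because $\sqrt{s_0}\le y$, and for $i\ge1$ it follows from optional stopping and \eqref{weak}. Finally,
\[
\sum_i\eps_i^\eta\le C\big((\tau/\sqrt{s_0})^\eta+\sigma^{\eta/2}\big),
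\]
and $\tau/\sqrt\sigma\le\sqrt\sigma$. This proves the lemma.
\end{proof}

\section{Construction of the shift}\label{sec:shift}

In this section $\tau\le\sigma\le\sigma_0$, $L'=2L$, and $\rho$ without an argument means $\rho(\xi)$. Constants do not depend on $\sigma$. Suppose that $-b(\tau)\le\rho\le1/4$. Let $T^-$ be the first time $v\ge\tau$ at which
\[
\rho(X_v)=-b(v),\qquad\text{or}\qquad\rho(X_v)=1,\qquad\text{or}\qquad v=\sigma .
\]
If $\rho>0$, define $T^0$ in the same way, with $0$ in place of $-b(v)$. If $\rho\ge b(\tau)$, define $T^+$ with $b(v)$ in place of $-b(v)$. These times are admissible, and $T^+\le T^0\le T^-$.

\subsection{A priori bounds}

\begin{lemma}\label{lem:stop}
For every stopping time $T$ with $\tau\le T\le T^-$,
\begin{gather*}
\E\,b(T)\le2b(\tau)+C\sigma^{1/4}\rho^+,\qquad
\E|Z_T|\le C(\rho^++b(\tau)),\\
\pr(\rho(X_T)=1)\le C\sigma(\rho^++b(\tau)).
\end{gather*}
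\end{lemma}

\begin{proof}
We have $Z_T\ge-2b(T)$, so optional stopping gives $\E|Z_T|\le\rho^++4\E\,b(T)$. By \eqref{weak},
\[
\E\,b(T)-b(\tau)=\int_0^\sigma b'(\tau+s)\pr(T>\tau+s)\,ds\le9\sigma^{1/4}\,\E|Z_T| .
\]
Since $36\sigma^{1/4}\le1/2$, the first two bounds follow.

If $\rho(X_T)=1$, then $Z$ reaches the level $1/2$ before $T$, and afterwards increases by at least $1/4$ within time $\sigma$. The first event has probability at most $2\E|Z_T|$. Given the first, the second has probability at most $C\sigma$ by Doob's inequality.
\end{proof}

\begin{lemma}\label{lem:apriori}
For $\tau\le1$ and $\xi\in\cS$ we have $N(\tau,\xi)\le C(\rho^++b(\tau))$.
\end{lemma}

\begin{proof}
By \eqref{crude} and \eqref{sides}, we may assume that $\tau\le\sigma_0/2$ and $-b(\tau)\le\rho\le1/4$. Take $\sigma=\sigma_0$ and $T=T^-$. By \eqref{FK}, \eqref{sides} and \eqref{crude},
\[
N(\tau,\xi)\le C\big(\E\,b(T)+\pr(\rho(X_T)=1)+\pr(T=\sigma_0)\big).
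\]
Now use Lemma~\ref{lem:stop} and \eqref{weak}.
\end{proof}

\subsection{Comparison with a linear problem}

\begin{proposition}\label{prop:outer}
There is a continuous function $a:\overline\Sigma\to(0,\infty)$ with the following property. For every $\eps>0$ there is $r>0$ such that, for $\tau\le r$ and $\xi\in K$ with $|\rho|\le r$,
\begin{align*}
N(\tau,\xi)&\le(a(\theta(\xi))+\eps)\rho^++Cb(\tau),\\
N(\tau,\xi)&\ge(a(\theta(\xi))-\eps)\rho^+-Cb(\tau)\qquad\text{if }\delta(\xi)\ge\tau/r .
\end{align*}
\end{proposition}

\begin{proof}
\emph{The linear problem.} For $-\infty<\tau\le\sigma$ put
\[
N^\sigma(\tau,\xi)=\E\big[N(\sigma,X_\sigma);\ 0<\rho(X_v)<1\text{ for all }v\in[\tau,\sigma]\big].
\]
If $\tau>0$ and $0<\rho\le1/4$, Lemmas~\ref{lem:apriori} and~\ref{lem:stop} give
\begin{equation}\label{Nsigma}
N^\sigma(\tau,\xi)\le C\,\E\big[|Z_{T^0}|+b(T^0)\big]\le C(\rho+b(\tau)).
\end{equation}
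For $\rho>1/4$ the resulting bound follows from \eqref{crude}.

The function $hN^\sigma$ is a bounded solution of the heat equation, in the time variable $-\tau$, in $\{\xi\in K:0<\rho<1\}$. It vanishes on the lateral boundary. Also, $H/(h\rho)\to1$ as $\rho\downarrow0$. By Lemma~\ref{lem:h}(e), there is a continuous function $a_\sigma$ on $\overline\Sigma$ such that
\begin{equation}\label{asigma}
N^\sigma(\tau,\xi)/\rho-a_\sigma(\theta(\xi))\to0\quad\text{uniformly as }\tau\to0,\ \rho\downarrow0 .
\end{equation}

\emph{The error.} Let $b(\tau)\le\rho\le1/4$ and $T=T^+$. The process $N^\sigma(v,X_v)$ is a martingale up to time $T$. We compare $N$ and $N^\sigma$ at $(T,X_T)$. If $\rho(X_T)=b(T)$, both are at most $Cb(T)$. If $\rho(X_T)=1$, both are bounded. Otherwise $T=\sigma$ and they are equal. So, by Lemma~\ref{lem:stop},
\begin{equation}\label{diff}
\E\big|N(T,X_T)-N^\sigma(T,X_T)\big|\le C(b(\tau)+\sigma^{1/4}\rho).
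\end{equation}
The upper bound in \eqref{FK} now gives
\begin{equation}\label{up}
N(\tau,\xi)\le N^\sigma(\tau,\xi)+C(b(\tau)+\sigma^{1/4}\rho).
\end{equation}

For the lower bound put
\[
\beta=\big(\tau/\min(\delta(\xi),\rho)\big)^\eta+\sigma^{\eta/2}.
\]
We have $Z_\tau\in[\rho/2,\rho]$ and $\E|Z_T|\le C\rho$. Lemma~\ref{lem:layer} with $Y=Z$ yields
\begin{equation}\label{Zzeta}
\E[|Z_\zeta|;\zeta\le T]\le C\beta\rho .
\end{equation}
By optional stopping, \eqref{Nsigma} and Lemma~\ref{lem:stop},
\[
\E[N^\sigma(T,X_T);\zeta\le T]=\E[N^\sigma(\zeta,X_\zeta);\zeta\le T]\le C(b(\tau)+\beta\rho).
\]
Moreover, $J\le\sigma$ by \eqref{sides}. The lower bound in \eqref{FK}, together with \eqref{diff} and \eqref{Nsigma}, gives
\begin{equation}\label{low}
N(\tau,\xi)\ge N^\sigma(\tau,\xi)-C(b(\tau)+\beta\rho).
\end{equation}

\emph{The limit $\sigma\to0$.} Fix $\theta\in\Sigma$, and let $\xi_\tau$ be the point with direction $\theta$ and $\rho(\xi_\tau)=\sqrt\tau$. By \eqref{asigma}, \eqref{up} and \eqref{low},
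\[
\limsup_{\tau\to0}\big|N(\tau,\xi_\tau)/\sqrt\tau-a_\sigma(\theta)\big|\le C\sigma^{\eta/2},
\]
with $C$ independent of $\theta$. Hence $a_\sigma$ converges uniformly, as $\sigma\to0$, to a continuous function $a$ on $\overline\Sigma$. In addition, $N(\tau,\xi_\tau)/\sqrt\tau\to a(\theta)$.

For $\rho\ge b(\tau)$ the two stated inequalities follow from \eqref{asigma}, \eqref{up} and \eqref{low}, if we choose first $\sigma$ and then $r$ small. Here we use that $\tau/\rho\le\tau^{1/4}$. For $\rho<b(\tau)$ they follow from Lemma~\ref{lem:apriori} and $N\ge0$.

\emph{Positivity.} Start from $\xi_\tau$. By optional stopping at $T\wedge\zeta$,
\[
Z_\tau\le\E[|Z_\zeta|;\zeta\le T]+\E\,b(T)+\pr(\rho(X_T)=1)+\pr(T=\sigma<\zeta).
\]
By \eqref{Zzeta} and Lemma~\ref{lem:stop}, we can fix $\sigma$, independently of $\theta$, so that $\pr(T=\sigma<\zeta)\ge\sqrt\tau/2$ for all small $\tau$. On this event $X_\sigma$ lies in $\{\xi\in\cS:\delta(\xi)\ge2L\sigma\}$, which is a compact subset of $\sigma\Omega$. By the strong maximum principle, $N(\sigma,\cdot)\ge c_\sigma>0$ on this set. Then \eqref{FK} gives $a(\theta)\ge e^{-\sigma}c_\sigma/2$ for all $\theta\in\Sigma$, and by continuity on $\overline\Sigma$.
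\end{proof}

We define
\[
A=2^pa .
\]
Comparing \eqref{chi} with \eqref{phi}, we obtain
\begin{equation}\label{phichi}
\varphi(\tau,\xi)-\log a(\theta(x))=\chi(t,x)+\frac{(|x|-2t)^2}{4t}+p\log\frac{2t}{|x|}.
\end{equation}

\section{Asymptotics ahead of the front}\label{sec:tail}

Proposition~\ref{prop:outer} determines $u$ at distances much larger than $t^{1/4}$ ahead of the front. We now remove this restriction.

\begin{proposition}\label{prop:inner}
Let $\xi\in\cS$ and $\varphi_0=\varphi(\tau,\xi)$. Uniformly as $\tau\to0$, $\varphi_0\to\infty$ and $\tau\varphi_0\to0$,
\begin{equation}\label{innerup}
N(\tau,\xi)\le(a(\theta(\xi))+o(1))\,\tau\varphi_0 .
\end{equation}
If in addition $\delta(\xi)/\tau\to\infty$, then
\begin{equation}\label{innereq}
N(\tau,\xi)=(a(\theta(\xi))+o(1))\,\tau\varphi_0 .
\end{equation}
Furthermore, for all sufficiently small $\tau$ and all $\xi\in\cS$,
\begin{equation}\label{ubound}
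u(t,x)\le C\frac{h(x)}{h_1(x)}(1+\varphi^+)e^{-\varphi^+},\qquad\varphi=\varphi(\tau,\xi).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{psi}, $\rho(\xi)\to0$. Write $a=a(\theta(\xi))$. For $v\ge\tau$ put $\ell=\ell(v)=(v-\tau)/\tau^2$. We use two barriers,
\[
\kappa(v)=0\qquad\text{and}\qquad\kappa(v)=\sqrt{\varphi_0}+\frac4\gamma\log(1+\ell).
\]
For either of them, let $T$ be the first time $v\ge\tau$ at which
\[
\varphi(v,X_v)=\kappa(v),\qquad\text{or}\qquad|X_v-\xi|=\tau^{1/4},\qquad\text{or}\qquad v=2\tau .
\]
This time is admissible for small $\tau$. Let $E_1$ be the event that the first condition holds at $T$. Let $E_2$ be the event that the second holds and the first does not. Let $E_3$ be the remaining event. Put $Y=\tau\varphi_0+Z-Z_\tau$.

\emph{Step 1: the martingale $Y$ follows $v\varphi(v,X_v)$.} With $\psi_v=\psi(v,X_v)$ we have
\[
v\varphi(v,X_v)-Y_v=v(\psi_v-\psi_\tau)+(v-\tau)(\psi_\tau+n/2).
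\]
For $v\le2\tau$, Lemma~\ref{lem:h}(a) gives $|\psi_v-\psi_\tau|\le C\log(2+|X_v-\xi|/\tau)$. By \eqref{psi}, the last term is at most $C\tau^2\ell\log(1/\tau)$ in modulus. Since $\ell\le1/\tau$, concavity of the logarithm bounds this by $C\tau\log(1+\ell)$. Put
\[
\Lambda=\log\Big(2+\sup_{v\ge\tau}\frac{|X_v-\xi|}{\tau(1+\ell(v))}\Big),\qquad
\Gamma_v=\Lambda+\log(1+\ell(v)).
\]
Lemma~\ref{lem:h}(d), summed over dyadic ranges of $\ell$, gives $\E\Lambda\le C$. We have shown that
\begin{equation}\label{follow}
|v\varphi(v,X_v)-Y_v|\le C\tau\Gamma_v,\qquad\tau\le v\le T .
\end{equation}

\emph{Step 2: the main contribution comes from $E_3$.} Up to time $T$ we have $\varphi\ge0$, and hence $Y_v\ge-C\tau\Gamma_v$. For $l>0$, optional stopping gives
\[
\E|Y_{T\wedge(\tau+\tau^2l)}|\le C\tau(\varphi_0+\log(1+l)).
\]
Applying \eqref{weak} to this stopping time, we get
\[
\pr(\ell(T)\ge l)\le C(\varphi_0+\log(1+l))/\sqrt l .
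\]
Integrating this against $dl/(1+l)$ over $l\ge\varphi_0^2$, we find $\E\Gamma_T\le C\log\varphi_0$. Consequently, using \eqref{weak} again,
\begin{equation}\label{EY}
\E|Y_T|\le C\tau\varphi_0,\qquad\pr(E_3)\le C\sqrt\tau\,\varphi_0 .
\end{equation}
On $E_1$ we have $|Y_T|\le C\tau(\sqrt{\varphi_0}+\Gamma_T)$ by \eqref{follow}. By Lemma~\ref{lem:h}(d), $\pr(E_2)\le Ce^{-c/\sqrt\tau}$, and $Y_T$ is bounded. Therefore
\begin{equation}\label{E12}
\E[|Y_T|;E_1\cup E_2]=o(\tau\varphi_0),\qquad\E[Y_T;E_3]=(1+o(1))\tau\varphi_0 .
\end{equation}

Fix a small $\eps>0$, take $r$ from Proposition~\ref{prop:outer}, and put $L'=\max(2L,1/r)$. On $E_3$, for small $\tau$, the bound \eqref{psi} gives
\[
|\rho(X_T)-Y_T|=|\rho(\xi)-\tau\varphi_0+n\tau/2|\le b(\tau),\qquad\rho(X_T)\ge-b(\tau).
\]
Also, $X_T$ is within $\tau^{1/4}$ of $\xi$. Proposition~\ref{prop:outer} and continuity of $a(\cdot)$ show that on $E_3$
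\begin{equation}\label{term}
\begin{aligned}
N(T,X_T)&\le(a+2\eps)Y_T+Cb(\tau),\\
N(T,X_T)&\ge(a-2\eps)Y_T-Cb(\tau)\qquad\text{if }T<\zeta .
\end{aligned}
\end{equation}
By \eqref{EY}, $b(\tau)\pr(E_3)=o(\tau\varphi_0)$.

\emph{Step 3: the upper bound.} Take $\kappa=0$. By \eqref{crude}, $N(T,X_T)\le C\tau$ on $E_1$, and $N(T,X_T)\le C$ on $E_2$. So \eqref{FK}, \eqref{E12} and \eqref{term} give
\[
N(\tau,\xi)\le C\tau+(a+2\eps+o(1))\tau\varphi_0 .
\]
This proves \eqref{innerup}.

It follows that, for some $R$, we have $N\le C\tau\varphi$ whenever $\tau\le1/R$ and $R\le\varphi\le1/(R\tau)$. For $\varphi>1/(R\tau)$ the same bound holds because $N\le C$. For $\varphi\le R$ we have $N\le C\tau e^\varphi$. Inserting these bounds into \eqref{uN}, we obtain \eqref{ubound}.

\emph{Step 4: the lower bound.} Take the second barrier. By \eqref{ubound} and (F), $q(u)\le Ce^{-\gamma\varphi/2}$ along the path up to time $T$. Since $v^{-2}dv\le d\ell$,
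\[
J\le Ce^{-\gamma\sqrt{\varphi_0}/2}\int_0^\infty\frac{d\ell}{(1+\ell)^2}\to0 .
\]
Suppose that $\delta(\xi)/\tau\to\infty$. Lemma~\ref{lem:layer}, with $y=\tau\varphi_0$ and $\sigma=2\tau$, gives $\E[|Y_\zeta|;\zeta\le T]=o(\tau\varphi_0)$. By optional stopping at $T\wedge\zeta$ and \eqref{E12},
\[
\E[Y_T;E_3,\ T<\zeta]=(1+o(1))\tau\varphi_0 .
\]
Now \eqref{FK} and \eqref{term} give $N(\tau,\xi)\ge(a-2\eps-o(1))\tau\varphi_0$. This proves \eqref{innereq}.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec:thm2}

We begin with the limiting geometry. Let $x_j\in\overline K$ and $|x_j|\to\infty$. By Lemma~\ref{lem:h}(a),(b) and interior gradient estimates, the functions $h(x_j+\cdot)/h_1(x_j)$ are locally bounded and equicontinuous. Distance functions are $1$-Lipschitz. Hence a regular subsequence exists.

Now let $(x_j)$ be regular. The function $g$ is harmonic in $K_\infty$, and $g_1(0)=1$. By Lemma~\ref{lem:h}(b), $\delta(x_j+\cdot)\to\delta_\infty$, so $\Omega_\infty\subset K_\infty$. By Lemma~\ref{lem:h}(a),
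\begin{equation}\label{logg}
|\log g_1(x)|\le C\log(2+|x|),\qquad x\in K_\infty .
\end{equation}
For fixed $x$ and $\lambda$ we have
\[
(1+\lambda/|x_j|)(x_j+x)=x_j+x+\lambda e+o(1).
\]
Homogeneity of $h$ therefore gives $g(x+\lambda e)=g(x)$. Thus $K_\infty=\R e+D$ for an open set $D\subset e^\perp$, and $g$ is a harmonic function on $D$.

The complement of $K$ satisfies the volume condition in (G), and this condition passes to the complement of $K_\infty$. So, for every $R$, Brownian motion in $e^\perp$ started in $D\cap\{\delta_\infty\le R\}$ leaves $D$ within unit time with probability at least $c(R)>0$.

\begin{lemma}\label{lem:unique}
At most one solution satisfies \eqref{tailA} and \eqref{tailB}.
\end{lemma}

\begin{proof}
Let $U_1,U_2$ be two such solutions, fix $\eps>0$, and put $w=U_1-(1+\eps)U_2$. Where $w>0$ we have $q(U_1)\ge q(U_2)$, and so
\[
\partial_tw-\Delta w\le(1-q(U_1))w\le w .
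\]
For $z\in\R$ and $y\in e^\perp$ define
\[
\Psi(t,z,y)=e^zw^+\big(t,(z+2t)e+y\big).
\]
This function is continuous, and $\partial_t\Psi\le\Delta\Psi$ on $\{\Psi>0\}$. By \eqref{tailA} and \eqref{tailB}, there is $R$ such that
\begin{equation}\label{supp}
\Psi\le Cg(y)(1+\omega^+),\qquad\{\Psi>0\}\subset\{y\in D\}\cap\big(\{\omega\le R\}\cup\{\delta_\infty\le R\}\big).
\end{equation}
By \eqref{logg}, $|\omega-z|\le C\log(2+|y|)$, and $\Psi$ has polynomial growth in $(z,y)$, uniformly in $t$.

Fix $(t,z,y)$. Let $B'$ and $B''$ be independent Brownian motions in $\R$ and $e^\perp$, started from $z$ and $y$. For every $l>0$,
\begin{equation}\label{sub}
\Psi(t,z,y)\le\E\big[\Psi(t-l,B'_l,B''_l);\ \Psi(t-v,B'_v,B''_v)>0\text{ for all }v\le l\big].
\end{equation}
Let $l$ be large. Divide $[0,l]$ into intervals with lengths between $\frac12\log^2l$ and $\log^2l$. Consider the following three events:
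\begin{enumerate}
\item[(1)] $|B'_v|+|B''_v|>l$ for some $v\le l$;
\item[(2)] on one of the intervals, $B''$ stays in $D\cap\{\delta_\infty\le R\}$;
\item[(3)] on one of the intervals, the oscillation of $B'$ exceeds $\log^2l$.
\end{enumerate}
Each has probability at most $Cl\,e^{-c\log^2l}$. By the Cauchy--Schwarz inequality, their contribution to \eqref{sub} tends to zero as $l\to\infty$.

Suppose that none of them occurs and that $\Psi>0$ along the path. By \eqref{supp}, every interval contains a time at which $\omega\le R$, and hence $B'\le R+C\log l$. Therefore $\max_{v\le l}B'_v\le2\log^2l$. By \eqref{supp} and independence, the remaining part of \eqref{sub} is at most
\[
C\log^2l\;\E\big[g(B''_l);B''\text{ stays in }D\text{ up to }l\big]\;\pr\Big(\max_{v\le l}B'_v\le2\log^2l\Big).
\]
The expectation is at most $g(y)$, because $g$ is non-negative and harmonic in $D$. The probability is $O(l^{-1/2}\log^2l)$. Letting $l\to\infty$, we get $\Psi=0$. Thus $U_1\le(1+\eps)U_2$ for all $\eps>0$, and by symmetry $U_1=U_2$.
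\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\chi(t_j,x_j)\to s$. Such $t_j$ exist for every $s$, because $\chi(\cdot,x_j)$ is continuous, tends to $-\infty$, and is at least $|x_j|-C$ at $t=1$. By Lemma~\ref{lem:h}(a), $t_j\to\infty$ and $|x_j|=2t_j+O(\log t_j)$. For fixed $t\in\R$ and $x\in K_\infty$, continuity of $A$ gives
\[
\chi(t_j+t,x_j+x)\to s+x\cdot e-2t-\log g_1(x)=\omega(t-s/2,x).
\]
By \eqref{phichi}, $\varphi-\log a(e)$ has the same limit along these points. Also, $(h/h_1)(x_j+x)\to(g/g_1)(x)$.

The functions $u(t_j+t,x_j+x)$ are equicontinuous. Every limit point is a solution of \eqref{kpp} in $\Omega_\infty$, defined for all $t\in\R$. Write it as $U(t-s/2,x)$. Note that $(g/g_1)e^{-\omega}=ge^{-z}$. Passing to the limit in \eqref{ubound} gives \eqref{tailA}.

By \eqref{uN} and \eqref{innereq}, for every $\eps>0$ there is $R$ such that
\[
\left|\frac{u(t,x)}{(h/h_1)(x)\,a(\theta(x))\,\varphi e^{-\varphi}}-1\right|\le\eps
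\]
whenever $x/t\in\cS$, $t\ge R$, $\delta(x)\ge R$ and $R\le\varphi\le t/R$. Passing to the limit in this inequality gives \eqref{tailB}. Together with Lemma~\ref{lem:unique}, this proves (i). It also shows that all limit points coincide, which proves (ii).

In the setting of (iii), the function $U(t+\lambda/2,x+\lambda e)$ is again a solution satisfying \eqref{tailA} and \eqref{tailB}. So it equals $U$.
\end{proof}

\section{Proofs of Theorem~\ref{thm1} and the corollaries}\label{sec:thm1}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By the Harnack inequality, $h_1(x)/h(x)\to1$ as $\delta(x)\to\infty$. Since $W$ is uniformly continuous, it suffices to prove that
\[
u(t_j,x_j)-W(\chi(t_j,x_j))\to0
\]
whenever $t_j$, $|x_j|$ and $\delta(x_j)$ tend to infinity. Passing to a subsequence, we may assume that $(x_j)$ is regular and $\chi(t_j,x_j)\to s\in[-\infty,\infty]$. Here $g\equiv1$ and $\Omega_\infty=\R^d$. The function $W(x\cdot e-2t)$ satisfies \eqref{tailA} and \eqref{tailB}, so it equals $U$.

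\emph{Case $s\in\R$.} Theorem~\ref{thm2}(ii) gives $u(t_j,x_j)\to W(s)$.

\emph{Case $s=+\infty$.} Then $|x_j|\ge t_j$ for large $j$. If $|x_j|\le4t_j$, then $\varphi\ge\chi-C$ by \eqref{phichi}, and $u(t_j,x_j)\to0$ by \eqref{ubound}. If $|x_j|>4t_j$, the same conclusion follows from the bound $u(t,\cdot)\le e^te^{t\Delta}u_0$ in $\R^d$.

\emph{Case $s=-\infty$.} Fix $\eps\in(0,1)$. Choose $R$ so that the principal Dirichlet eigenvalue of $B(0,R)$ is at most $1-q(1-\eps)$. Let $w$ be the corresponding eigenfunction, with $w(0)=\max w=1$. Then $(1-\eps)w$ is a stationary subsolution in this ball. Choose $s'$ with $W(s'+R)>1-\eps$.

For large $j$ there is $t_j'\in[1,t_j]$ with $\chi(t_j',x_j)=s'$. By Theorem~\ref{thm2}(ii), $u(t_j',\cdot)\ge1-\eps$ on $B(x_j,R)$ for large $j$. Comparison with $(1-\eps)w(\cdot-x_j)$ gives $u(t_j,x_j)\ge1-\eps$. Hence $u(t_j,x_j)\to1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
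Let $h_D$ be the positive harmonic function of $D$, normalised so that its maximum over the unit ball is $1$. By the boundary Harnack principle \cite{JK}, the ratio $h(x)/h_D(y)$, where $y$ is the projection of $x$ on $e^\perp$, has a limit $c_0\in(0,\infty)$ as $x\to e$. By homogeneity,
\[
h((r+z)e+y)=(c_0+o(1))\,r^{p-p_D}h_D(y),\quad r\to\infty,
\]
locally uniformly in $(z,y)$. So every sequence $r_je$ with $r_j\to\infty$ is regular, with $g=h_D$ and $\Omega_\infty=\R e+D$. For $r=2t-(\frac{d+2}2+p_D)\log t$ we get
\[
\chi(t,re)\to c:=p_D\log2-\log(c_0A(e)).
\]
By Theorem~\ref{thm2}(iii), $U(t,x)=\Phi_D(x\cdot e-2t,y)$ for some function $\Phi_D$. Part (ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Take $K=\{x_d>0\}$ and $h(x)=x_d^+$, so that $p=1$. Let $t_j\to\infty$, and let $P_j$ be a point of $\lambda\mathbb Ze_1$ nearest to $\mu(t_j)e_1$. The sequence $(P_j)$ is regular, with $g=h$ and $\Omega_\infty=\Omega$. Let $U$ be the solution given by Theorem~\ref{thm2}; it is pulsating by part (iii). Since $h_1(P_j)=1$,
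\[
\chi(t_j,P_j)=|P_j|-\mu(t_j)-2c+o(1),\qquad 2c=\log(A(e_1)/2).
\]
Along a subsequence this converges to some $s$. By parts (ii) and (iii), locally uniformly in $x$,
\[
u(t_j,P_j+x)=U(-s/2,x)+o(1)=U(\mu(t_j)/2+c,P_j+x)+o(1).
\]
As the sequence $t_j$ was arbitrary, the corollary follows.
\end{proof}

\section{A weak-type inequality for martingales}\label{sec:ineq}

It remains to prove \eqref{weak}. It is a form of Burkholder's inequality for the square function \cite{Bu}.

\begin{lemma}\label{lem:weak}
Let $(Y_v)_{v\ge0}$ be a continuous martingale with deterministic $Y_0$, and let $T$ be a bounded stopping time. Suppose that $\langle Y\rangle_v\ge v/2$ for $v\le T$. Then $\sqrt s\,\pr(T\ge s)\le3\,\E|Y_T|$ for all $s>0$.
\end{lemma}

\begin{proof}
Let $S=\inf\{v:|Y_v|\ge\sqrt s\}$. By Doob's inequality, $\pr(S\le T)\le\E|Y_T|/\sqrt s$. If $|Y_0|\ge\sqrt s$, this proves the claim. Otherwise $|Y_{S\wedge T}|\le\sqrt s$, and
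\[
\frac s2\,\pr(s\le T<S)\le\E\langle Y\rangle_{S\wedge T}\le\E Y_{S\wedge T}^2\le\sqrt s\,\E|Y_T| .
\]
Adding the two bounds gives the result.
\end{proof}

\end{document}
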